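\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\val}{val}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\CC{\mathcal{C}}
\def\HH{\mathcal{H}}
\def\NN{\mathcal{N}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Does it pay to see the data?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An adversary modifies data points, with $q$ options for each point and a limit on the average cost. A test then examines $k$ of the modified points. An outsider must fix a rule in advance, while an insider first sees the whole sample of size $n$ from which the $k$ points will be drawn. How much better can the insider do? We show that the largest possible advantage is $k^{3/2} \log q/\sqrt{n}$ up to a logarithmic factor, and that it is exactly of order $1/\sqrt{n}$ for fixed $k$ and $q$. As a consequence, the maximum cut density of a graph, and the value of any dense constraint satisfaction problem, can be estimated within $\e$ from $O(\e^{-2})$ random vertices. This is optimal and improves the long-standing bound $O(\e^{-4})$. Another consequence is that $k^3 \log^2 q$ samples, up to a factor $\log^2 k$, are sufficient and in general necessary to make a $k$-sample algorithm that withstands outsiders withstand insiders.
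\end{abstract}

\maketitle

\section{Introduction}

Whoever looks at a random sample before making decisions can exploit its accidents. An optimizer finds patterns that are absent from the population, and an attacker plants patterns that no fixed rule could produce.

\begin{quote}
{\em What is it worth to see the data first?}
\end{quote}

Suppose that an adversary applies one of $q$ ``tricks'' to each of $n$ independent data points. A test then looks at $k$ of the modified points, chosen at random, and the adversary wants the test to accept. An {\em outsider} treats every point separately, by a rule fixed in advance. An {\em insider} studies the entire sample and coordinates the tricks.

\begin{question}[The insider's advantage] \label{q: main}
{\em By how much can the insider's chance of success exceed that of the best outsider?}
\end{question}

For $n=k$ the insider controls everything the test sees, and the advantage can be large. As $n$ grows, the test is less and less likely to pick the points that were prepared to fit together. How quickly does the advantage fade?

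\subsection{A formal viewpoint}
Let $\mu$ be a probability distribution on a finite set $\Omega$. None of our bounds depends on the size of $\Omega$. Applying a trick $t \in [q]=\{1,\ldots,q\}$ to $x \in \Omega$ produces the modified point $z=(x,t)$ in $Z=\Omega\times[q]$, at a cost $\rho(z) \in [0,\infty)$. The first trick is free: $\rho(x,1)=0$. The average cost may not exceed a budget $b \ge 0$. A test is a function $f: Z^k \to [0,1]$, the probability of acceptance. This model covers tests that see only the outcome of a trick. It also covers points with fewer than $q$ options, since the free trick can be repeated.

Write $\nu(g)$ for $\int g \, d\nu$. An outsider chooses a distribution from the set
$$
\Pi = \left\{ \text{distributions $\pi$ on $Z$ with first marginal $\mu$ and $\pi(\rho) \le b$} \right\},
$$
so the best outsider succeeds with probability
$$
\Out = \max_{\pi \in \Pi} \pi^{\otimes k}(f).
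$$
An insider sees a sample $X=(X_1,\ldots,X_n)$ of independent points with law $\mu$ and chooses $z_i=(X_i,t_i)$ so that $\frac1n \sum_i \rho(z_i) \le b$. The best insider succeeds with probability
\begin{equation} \label{eq: In}
\In(X) = \max_{t_1,\ldots,t_n} \; \frac{(n-k)!}{n!} \sum_{i_1,\ldots,i_k \text{ distinct}} f(z_{i_1},\ldots,z_{i_k}),
\end{equation}
where the maximum is over the choices within the budget. Question~\ref{q: main} asks for the {\em insider's advantage}
$$
\Gamma(n,k,q) \coloneqq \sup \big( \E \In(X) - \Out \big),
$$
the supremum being over all $\Omega$, $\mu$, $\rho$, $b$ and $f$. Throughout, $2 \le k \le n$ and $q \ge 2$. The signs $\lesssim$, $\gtrsim$, $\asymp$ hide absolute constants, and $c$, $C$ denote positive absolute constants.

\subsection{Related work}
Question~\ref{q: main} has been studied in two guises.

The older one is the {\em sample complexity of dense optimization}. Goldreich, Goldwasser and Ron \cite{GGR} discovered that the maximum cut density of a graph can be estimated within $\e$ from a random induced subgraph whose size is polynomial in $1/\e$. This was extended to constraint satisfaction problems in \cite{AE, AFKK}, and to large alphabets in \cite{BHHS}. Alon, Fernandez de la Vega, Kannan and Karpinski \cite{AFKK} showed that $O(\e^{-4}\log(1/\e))$ vertices suffice. The logarithm was removed by Rudelson and Vershynin \cite{RV} for binary constraints, and by Mathieu and Schudy \cite{MS} in general. The lower bound is of order $\e^{-2}$. To our knowledge, the gap between $\e^{-2}$ and $\e^{-4}$ has remained open, even for the maximum cut.

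The newer one is the comparison of {\em adaptive and oblivious adversaries} in robust statistics, which was proposed in \cite{BLMT}. A polynomial separation between them was found for mean testing in \cite{CHLLN}. Blanc and Valiant \cite{BV}, whose cost model we use, proved that the separation is never worse than polynomial: $\Gamma(n,k,q) \le \e$ once $n \gtrsim \e^{-4} k^4 \log^2 q$. They also showed that a dependence on $\log q$ is unavoidable. The correct order of $n$ was left open.

\subsection{Main results}
We determine the rate in both problems.

\begin{theorem}[The insider's advantage, informal] \label{thm: informal}
For fixed $k$ and $q$,
\begin{equation} \label{eq: fixed}
\Gamma(n,k,q) \asymp \frac{1}{\sqrt n},
\end{equation}
with constants depending on $k$ and $q$. Moreover, for all $q \ge 5$ and $n \ge k^3 \log^2 q$,
\begin{equation} \label{eq: general}
\frac{k^{3/2} \log q}{\sqrt n} \lesssim \Gamma(n,k,q) \lesssim \frac{k^{3/2} \log q}{\sqrt n} \, \log n.
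\end{equation}
\end{theorem}

The upper bounds are stated precisely in Theorem~\ref{thm: upper}. They are achieved by an outsider who imitates the insider through a {\em matching strategy}, described in Section~\ref{s: matching}. The lower bounds are in Theorem~\ref{thm: lower}. They come from an insider who uses a {\em hidden table strategy}, described in Section~\ref{s: table}.

\subsection{Example: the maximum cut}
Let $\Omega$ be the vertex set of a graph. Let there be two free tricks, ``left'' and ``right'', and let the test accept a pair of vertices if they are adjacent and lie on different sides. The outsider cuts the whole graph. The insider cuts the sampled subgraph, and can adapt the cut to the sample. By \eqref{eq: fixed}, this gains only $O(1/\sqrt n)$ in density. So $O(\e^{-2})$ random vertices determine the maximum cut density within $\e$, which closes the gap mentioned above. Theorem~\ref{thm: csp} gives the same conclusion for every constraint satisfaction problem.

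\subsection{Example: corrupted training data}
Suppose that an algorithm needs $k$ samples and works no matter which outsider corrupts them. To defend it against insiders, collect $n$ samples and run the algorithm on $k$ random ones. By Corollary~\ref{cor: upgrade}, the failure probability rises by at most $\e$ if
$$
n \gtrsim \e^{-2} k^3 \log^2 q \cdot \log^2(2k/\e).
$$
Could a cleverer defense use far fewer samples? In general, no. Theorem~\ref{thm: fake} presents a problem that is solvable against outsiders with $O(k)$ samples, and in which an insider defeats {\em every} algorithm that has fewer than $ck^3\log^2 q$ samples.

\subsection{What about the method?}
We take the contrast between insiders and outsiders from the work of Mendelson, Paouris and Vershynin \cite{MPV} on detecting a corrupted Gaussian vector. They bound the power of an insider by a width, using a convex test. They also build undetectable fakes from the following observation: a choice that depends only on the absolute values of the data survives a change of signs.

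Our argument resembles theirs with the roles reversed, in that the outsider has to fake the work of the insider. Such a fake can be exposed only by linear tests, whose power is again a width. These tests depend on the sample, which is the main obstacle. We enlarge them to a family that depends only on the ``absolute values'' of a doubled sample, and then flip the signs.

The individual tools are known. Doubling the sample goes back to \cite{VC}, and it has been applied to data-dependent families of functions in learning theory, see \cite{FGKLMS}. For dense optimization, linear programming duality was used in \cite{AFKK} and symmetrization in \cite{RV}. Both papers first approximate the instance by a simpler one, and we avoid that step. Our lower bound uses a consistency check between rows and columns, of the kind familiar from tensor codes and from birthday repetition \cite{AIM}.

\section{When can an outsider keep up?}

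\begin{theorem}[The outsider keeps up] \label{thm: upper}
For all $2 \le k \le n$ and $q \ge 2$,
$$
\Gamma(n,k,q) \lesssim \frac{k^{3/2}}{\sqrt n} \,
\min \left\{ \sqrt{q \log q}, \;\; \log q \cdot \log\Big(e+\frac{n}{k \log^2 q}\Big) \right\}.
$$
\end{theorem}

\begin{proof}
Averaging $f$ over the permutations of its arguments changes neither $\In$ nor $\Out$, so we may assume that $f$ is symmetric.

For a nonnegative measure $m$ on $\Omega$, let $\NN(m)$ be the set of probability distributions $\nu$ on $Z^{k-1}$ such that
$$
\nu\big( (x_1,t_1),\ldots,(x_{k-1},t_{k-1}) \big) \le m(x_1) \cdots m(x_{k-1})
\quad \text{at every point}.
$$
This set is convex and compact, and it grows with $m$. For $\nu \in \NN(m)$ and $\lambda \ge 0$, define
$$
g_\nu(z) = \int f(z,w) \, d\nu(w),
\qquad
h_{\nu,\lambda}(x) = \max_{t \in [q]} \big( g_\nu(x,t) - \lambda \rho(x,t) \big),
$$
and put $\HH(m) = \{ h_{\nu,\lambda} : \nu \in \NN(m), \, \lambda \ge 0 \}$. These functions take values in $[0,1]$, since the first trick is free. Let $\mu_X$ be the empirical distribution of $X$, and set
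$$
\Delta(X) = \sup_{h \in \HH(\mu+\mu_X)} (\mu_X-\mu)(h).
$$

\smallskip
{\em Step 1: passing the linear tests.}
Fix $X$ and an optimal choice $z_1,\ldots,z_n$ in \eqref{eq: In}. Let $\alpha$ be the empirical distribution of the points $z_i$. We claim that some $\pi \in \Pi$ satisfies
\begin{equation} \label{eq: matching}
(\alpha-\pi)(g_\nu) \le \Delta(X) \quad \text{for all } \nu \in \NN(\mu+\mu_X).
\end{equation}
The left side is affine in $\pi$ and in $\nu$, and both range over convex compact sets. By the minimax theorem, it suffices to find a suitable $\pi$ for each $\nu$ separately.

So fix $\nu$ and maximize $\pi(g_\nu)$ over $\Pi$. This linear program is feasible and bounded. Dualizing the budget constraint, we obtain $\lambda \ge 0$ such that
$$
\max_{\pi \in \Pi} \pi(g_\nu) = \lambda b + \mu(h_{\nu,\lambda}).
$$
The insider obeys the same budget, so
$$
\alpha(g_\nu) \le \lambda b + \alpha(g_\nu - \lambda\rho) \le \lambda b + \mu_X(h_{\nu,\lambda}).
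$$
Subtracting the first formula from the second proves the claim.

\smallskip
{\em Step 2: passing the test $f$.}
Take $\pi$ as in \eqref{eq: matching}. We have $\alpha(x,t) \le \mu_X(x)$ and $\pi(x,t) \le \mu(x)$. Hence the distributions $\nu_j = \alpha^{\otimes j} \otimes \pi^{\otimes (k-1-j)}$ belong to $\NN(\mu+\mu_X)$. Replacing one factor at a time gives
$$
\alpha^{\otimes k}(f) - \pi^{\otimes k}(f) = \sum_{j=0}^{k-1} (\alpha-\pi)(g_{\nu_j}) \le k \Delta(X).
$$
The probability that $k$ independent uniform indices in $[n]$ are not distinct is at most $k^2/n$. Thus $\In(X) \le \alpha^{\otimes k}(f) + k^2/n$, and so
\begin{equation} \label{eq: In Out}
\In(X) \le \Out + k\Delta(X) + k^2/n.
\end{equation}

\smallskip
{\em Step 3: flipping the signs.}
Let $X'$ be an independent copy of $X$, and let $\HH = \HH(\mu+\mu_X+\mu_{X'})$. Given $X$, each function $h \in \HH(\mu+\mu_X)$ satisfies $\mu(h) = \E_{X'} \mu_{X'}(h)$, and it belongs to $\HH$ for every $X'$. Therefore
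$$
\E \Delta(X) \le \E \sup_{h \in \HH} \frac1n \sum_{i=1}^n \big( h(X_i)-h(X_i') \big).
$$
The family $\HH$ is determined by the unordered pairs $\{X_i,X_i'\}$. By Lemma~\ref{lem: flipping} below, we may multiply the terms by independent random signs $\e_i$. Splitting the supremum in two, we get
$$
\E \Delta(X) \le 2 \E \sup_{h \in \HH} \frac1n \sum_{i=1}^n \e_i h(X_i).
$$
Condition on $X$ and $X'$, and bound the right side by Lemma~\ref{lem: width} below. Substitute the result into \eqref{eq: In Out} and note that $k^2/n \le k^{3/2}/\sqrt n$. This gives the theorem.
\end{proof}

We owe the reader two lemmas. The first resembles the sign flipping lemma of \cite{MPV}. The unordered pair plays the role of the absolute value, and the order within the pair plays the role of the sign.

\begin{lemma}[Sign flipping] \label{lem: flipping}
Let $X_1,X_1',\ldots,X_n,X_n'$ be independent points with law $\mu$. Let $\HH$ be a family of functions $\Omega \to [0,1]$ that is determined by the unordered pairs $\{X_i,X_i'\}$. If $\e_i$ are independent uniform signs, independent of the points, then
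$$
\E \sup_{h \in \HH} \sum_i \big( h(X_i)-h(X_i') \big)
= \E \sup_{h \in \HH} \sum_i \e_i \big( h(X_i)-h(X_i') \big).
$$
\end{lemma}

\begin{proof}
Fix the signs, and exchange $X_i$ with $X_i'$ whenever $\e_i=-1$. This preserves both the joint distribution of the points and the family $\HH$, and it turns one supremum into the other.
\end{proof}

The second lemma says that the family of tests has small width.

\begin{lemma}[Width] \label{lem: width}
Let $m$ be a measure on $\Omega$ of total mass $3$, and let $x_1,\ldots,x_n \in \Omega$. Put $L=\log(3q)$ and $H=kL$. Then
$$
W \coloneqq \E \sup_{h \in \HH(m)} \frac1n \sum_{i=1}^n \e_i h(x_i)
\lesssim \min \left\{ \sqrt{\frac{Hq}{n}}, \;\; \sqrt{\frac{HL}{n}} \, \log\Big(e+\frac{n}{HL}\Big) \right\}.
$$
\end{lemma}

\begin{proof}
The measure that dominates $\NN(m)$ has total mass $(3q)^{k-1} \le e^H$. So there is a probability distribution $\nu_0$ on $Z^{k-1}$ such that
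\begin{equation} \label{eq: domination}
\nu \le e^H \nu_0 \quad \text{for all } \nu \in \NN(m).
\end{equation}
Define $n \times q$ arrays $u^\nu_{it} = g_\nu(x_i,t)$ and $v^\lambda_{it} = \min(\lambda\rho(x_i,t),1)$. A trick with $\lambda\rho \ge 1$ never beats the free trick, with or without this truncation. Hence
\begin{equation} \label{eq: max}
h_{\nu,\lambda}(x_i) = \max_t \big( u^\nu_{it} - v^\lambda_{it} \big).
\end{equation}

\smallskip
{\em The first bound.}
Maurer's contraction inequality \cite{Maurer} states that if $\phi: \R^q \to \R$ is $1$-Lipschitz in the Euclidean norm and $U$ is a bounded set of $n \times q$ arrays, then
$$
\E \sup_{u \in U} \sum_i \e_i \, \phi(u_{i1},\ldots,u_{iq}) \le \sqrt2 \, \E \sup_{u \in U} \sum_{i,t} \e_{it} u_{it},
$$
where $\e_{it}$ are independent uniform signs. Applying it to \eqref{eq: max}, we get
$$
\frac{nW}{\sqrt2} \le \E \sup_\nu \nu(S) + \E \sup_\lambda \sum_{i,t} \e_{it} v^\lambda_{it},
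\quad \text{where } S(w) = \sum_{i,t} \e_{it} f\big((x_i,t),w\big).
$$
For $s>0$, Jensen's inequality and \eqref{eq: domination} give $e^{s\nu(S)} \le e^H \nu_0(e^{sS})$. Also $\E e^{sS(w)} \le e^{s^2nq/2}$ for each $w$. Optimizing in $s$ shows that the first term is at most $\sqrt{2Hnq}$.

For the second term, list the pairs $(i,t)$ in order of decreasing cost. Each array $v^\lambda$ is a convex combination of indicators of initial segments of this list, including the empty one. So the supremum is at most the maximum of a simple random walk with $nq$ steps. By Doob's inequality, its mean is at most $2\sqrt{nq}$. The first bound follows.

\smallskip
{\em The second bound.}
Equip the arrays with the metric
$$
d(u,u')^2 = \frac1n \sum_i \max_t |u_{it}-u'_{it}|^2,
$$
and fix $\delta \in (0,1]$. We cover the arrays $u^\nu$ by Maurey's empirical method. Draw $w_1,\ldots,w_p$ independently from $\nu$, where $p=\lceil 2L/\delta^2 \rceil$, and put
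$$
\hat u_{it} = \frac1p \sum_{j=1}^p f\big((x_i,t),w_j\big).
$$
By Hoeffding's inequality, $\max_t |\hat u_{it}-u^\nu_{it}|$ exceeds $s$ with probability at most $2qe^{-2ps^2}$. Integrating, we find that $\E d(\hat u,u^\nu)^2 \le (1+\log 2q)/(2p) \le L/p$. Thus the set
$$
E_\nu = \{ (w_1,\ldots,w_p) : d(\hat u,u^\nu) \le \delta \}
$$
has $\nu^{\otimes p}$-measure at least $1/2$. By \eqref{eq: domination}, its $\nu_0^{\otimes p}$-measure is at least $e^{-Hp}/2$. If $d(u^\nu,u^{\nu'})>2\delta$, then $E_\nu$ and $E_{\nu'}$ are disjoint. It follows that the arrays $u^\nu$ have a $2\delta$-net of size at most $2e^{Hp}$.

Next, every entry of $v^\lambda$ is nondecreasing in $\lambda$. So the function $\psi(\lambda) = \frac1n \sum_{i,t} v^\lambda_{it}$, which takes values in $[0,q]$, satisfies $d(v^\lambda,v^{\lambda'})^2 \le |\psi(\lambda)-\psi(\lambda')|$. Hence the arrays $v^\lambda$ have a $\delta$-net of size at most $1+q/\delta^2$.

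Let $N(\delta)$ be the covering number of $\HH(m)$ in the metric $\big(\frac1n\sum_i (h(x_i)-h'(x_i))^2\big)^{1/2}$. By \eqref{eq: max}, the two nets together give $\log N(\delta) \lesssim HL/\delta^2$ for all $\delta \in (0,1]$. Dudley's inequality (see \cite[Section~8.1]{V book}), applied to an $a$-net, yields
$$
W \lesssim a + \frac{1}{\sqrt n} \int_a^1 \sqrt{\log N(\delta)} \, d\delta
\lesssim a + \sqrt{\frac{HL}{n}} \, \log\frac1a
\quad \text{for every } a \in (0,1].
$$
Choose $a = \min(1,\sqrt{HL/n})$.
\end{proof}

\begin{remark}[Width instead of cardinality]
To reach accuracy $\e$, one could discretize the tests and take a union bound. A net at scale $\e$ has about $\exp(\e^{-2})$ elements, so this would require $n \gtrsim \e^{-4}$. The first bound in Lemma~\ref{lem: width} uses no net, and this is where the exponent is halved.
\end{remark}

\subsection{How to imitate an insider? A matching strategy} \label{s: matching}
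The proof of Theorem~\ref{thm: upper} tells the outsider what to do without access to the real sample.

\smallskip
\begin{quote}
{\bf Matching strategy.} {\em Draw a private sample $X$ and play the insider on it, obtaining an empirical distribution $\alpha$. Then corrupt the real data by the rule $\pi \in \Pi$ that minimizes the largest value of $(\alpha-\pi)(g_\nu)$ over $\nu \in \NN(\mu+\mu_X)$.}
\end{quote}
\smallskip

For the defender, the conclusion reads as follows.

\begin{corollary}[Defense by subsampling] \label{cor: upgrade}
Let $\e \in (0,1)$. Suppose that an algorithm with $k$ samples fails with probability at most $\eta$ against every outsider. Run it on $k$ random points out of
$$
n \ge C \e^{-2} k^3 \min\left\{ q \log q, \; \log^2 q \cdot \log^2(2k/\e) \right\}.
$$
Then it fails with probability at most $\eta+\e$ against every insider.
\end{corollary}

\begin{proof}
Let $f$ be the failure probability on a given input. For such $n$, Theorem~\ref{thm: upper} gives $\Gamma(n,k,q) \le \e$.
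\end{proof}

\section{How many variables reveal the optimum?}

A constraint satisfaction problem of arity $k$ over the alphabet $[q]$ consists of a set $V$ of $N$ variables and a payoff function $[q]^k \to [0,1]$ for every ordered $k$-tuple of distinct variables. For $S \subset V$ and an assignment $\sigma: S \to [q]$, let $\val(S,\sigma)$ be the average payoff of the tuples inside $S$. Put $\val(S) = \max_\sigma \val(S,\sigma)$. For the maximum cut, $k=q=2$, and $\val(V)$ is the size of the largest cut divided by $\binom N2$.

\begin{theorem}[Sampling a constraint satisfaction problem] \label{thm: csp}
Let $S$ be a uniformly random subset of $V$ of size $n$, where $k \le n \le N$. Then
$$
\E \big| \val(S)-\val(V) \big| \lesssim \frac{k^{3/2}}{\sqrt n} \, \min\left\{ \sqrt{q \log q}, \; \log q \cdot \log n \right\}.
$$
In particular, if $n \ge C\e^{-2} k^3 q \log q$, then $|\val(S)-\val(V)| \le \e$ with probability at least $0.9$.
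\end{theorem}

\begin{proof}
We may assume that $k^2 \le n$, since otherwise the bound is trivial. Put $v=\val(V)$. Let $\mu$ be uniform on $\Omega=V$, and make all tricks free. Let $f$ equal the payoff on tuples of distinct variables, and let $f=v$ on all other tuples. The probability $p$ that $k$ independent variables are distinct is at least $1/2$.

Any $\pi \in \Pi$ defines a random assignment $\sigma$, in which the values of the variables are drawn independently. Then $\pi^{\otimes k}(f) = p \E\val(V,\sigma) + (1-p)v \le v$. Hence $\Out \le v$.

Draw a sample $X$, and let $S$ be a uniformly random set of size $n$ that contains all the points $X_i$. Then $S$ is uniformly distributed. Given $S$, the law of $X$ is invariant under the permutations of $S$. By symmetry, any $k$ given entries of $X$ are distinct with conditional probability $p$. For an assignment $\sigma$ of $S$, let $U_\sigma$ be the average in \eqref{eq: In} for the tricks $t_i=\sigma(X_i)$. If $\sigma$ depends only on $S$, we conclude that
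\begin{equation} \label{eq: conditional}
\E [U_\sigma \mid S] - v = p \, \big( \val(S,\sigma) - v \big).
\end{equation}

First let $\sigma$ be optimal for $S$. Since $U_\sigma \le \In(X)$, the identity \eqref{eq: conditional} gives
$$
\E \val(S) - v \le 2\Gamma(n,k,q).
$$
Next let $\sigma$ be a fixed assignment that is optimal for $V$. Now $U_\sigma$ is a $U$-statistic of order $k$ with mean $v$ and kernel in $[0,1]$, so its variance is at most $k/(4n)$ by \cite{Hoeffding}. From \eqref{eq: conditional} we get
$$
\E \big(v-\val(S)\big)_+ \le \E |\val(S,\sigma)-v| \le 2\E|U_\sigma-v| \le \sqrt{k/n}.
$$
As $|a| = a+2(-a)_+$, the two estimates give $\E|\val(S)-v| \le 2\Gamma(n,k,q)+2\sqrt{k/n}$. It remains to apply Theorem~\ref{thm: upper} and Markov's inequality.
\end{proof}

\begin{remark}[The rate is optimal]
It is well known that no estimator based on a random induced subgraph can do with fewer than $c\e^{-2}$ vertices. Take a large complete bipartite graph with a fraction $\beta$ of the vertices on one side. Its maximum cut density is close to $2\beta(1-\beta)$. The subgraph reveals no more than $n$ tosses of a coin with bias $\beta$, and telling $\beta=1/4$ from $\beta=1/4+4\e$ takes $c\e^{-2}$ tosses.
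\end{remark}

\section{When does the insider win?}

\begin{theorem}[The insider wins] \label{thm: lower}
We always have $\Gamma(n,k,q) \gtrsim 1/\sqrt n$. If $q \ge 5$ and $n \ge k^3 \log^2 q$, then
$$
\Gamma(n,k,q) \gtrsim \frac{k^{3/2} \log q}{\sqrt n}.
$$
\end{theorem}

The second bound rests on the following game, which has a parameter $\delta \in (0,1/2]$. Let $\ell = \lfloor \log_4(q-1) \rfloor$, so that $1 \le \ell \le \log q$ and $\ell \asymp \log q$. Let $\CC \subset \{0,1\}^\ell$ be a maximal set of words with pairwise Hamming distances at least $\ell/4$. The open balls of radius $\ell/4$ around these words cover the cube, so Hoeffding's inequality gives $|\CC| \ge e^{\ell/8}$.

A data point is a uniformly random triple
$$
x=(j,r,s) \in [k] \times [\ell] \times \{-1,1\}^{\CC}.
$$
We call $(j,r)$ its {\em cell}. The free trick leaves the point {\em blank}. Every other trick marks it with a ``row'' $u \in \CC$ and a ``column'' $v \in \{0,1\}^\ell$. The mark costs $0$ if $s(u)=1$, and $1$ if $s(u)=-1$. There are at most $1+4^\ell \le q$ tricks. The budget is $1/2-\delta$.

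The test accepts $k$ points if none is blank and any two of them, $(j,r,s,u,v)$ and $(j',r',s',u',v')$, satisfy
\begin{equation} \label{eq: consistency}
u(r')=v'(r) \quad \text{whenever } j=j'.
\end{equation}
A {\em table} $\theta$ assigns a word $\theta_{jr} \in \CC$ to each cell. To mark a point {\em according to $\theta$} means to take $u=\theta_{jr}$ and $v(r')=\theta_{jr'}(r)$ for all $r'$. Points marked according to one table always pass the test. For a table chosen in advance, however, the average cost is $1/2$, which is slightly over the budget.

\begin{proof}[Proof of Theorem~\ref{thm: lower}]
For the first bound, let both the data $x$ and the free tricks $t$ be signs, with $x$ uniform, and let $f=(1+x_1t_2)/2$. Then $\Out=1/2$. The insider sets every $t_i$ equal to the sign of $\sum_j X_j$ and achieves $\frac12+\frac{1}{2n}|\sum_j X_j|$. The mean of this exceeds $1/2$ by at least $c/\sqrt n$.

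This also proves the second bound when $k\ell^2$ is at most an absolute constant. So assume that $k\ell^2$ is large, and play the game above. Write $X_i=(j_i,r_i,s_i)$. The insider chooses the table that attains
$$
G = \sum_{(j,r)} \; \max_{u \in \CC} \sum_{i:\, (j_i,r_i)=(j,r)} s_i(u).
$$
Marking the sample according to this table has total cost $(n-G)/2$.

Each of the $k\ell$ cells contains at least $\lfloor n/(k\ell) \rfloor \ge \ell$ points with probability at least $1/2$. Given that a cell has $m$ points, its contribution to $G$ is the maximum of $|\CC|$ independent simple random walks at time $m$. The mean of this maximum is nonnegative. If $m \ge \ell$, it is at least $c\sqrt{m\log|\CC|}$, by the standard lower bound on binomial tails. Therefore
$$
\E G \ge c_1 \ell \sqrt{kn}
$$
for an absolute constant $c_1 \in (0,1]$. Changing one point changes $G$ by at most $2$, so $\Var G \le n$ by the Efron--Stein inequality \cite{BLM}.

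Take $\delta = \frac{c_1}{8} \ell\sqrt{k/n}$. Then $\E G \ge 8\delta n$, and our assumptions give $k\delta \le 1$ and $\delta n \ge 1$. To stay within the budget, the insider leaves some of the costly points blank. The number $B$ of blanks required satisfies
$$
B \le (\delta n+1-G/2)_+ \le \tfrac12 (4\delta n-G)_+ \le \frac{(G-\E G)^2}{32\delta n}.
$$
In the last step we used the inequality $(y-a)_+ \le y^2/(4a)$ with $y=\E G-G$ and $a=4\delta n$. Hence $\E B \le 1/(32\delta)$. The test accepts unless it picks a blank point, so
$$
\E \In(X) \ge 1-\frac{k \E B}{n} \ge 1 - \frac{2}{c_1^2 k\ell^2} \, k\delta.
$$
By Lemma~\ref{lem: caught} below, $\Out \le 1-c_0k\delta$. Since $k\ell^2$ is large, the advantage is at least $c_0k\delta/2 \asymp k^{3/2}\log q/\sqrt n$.
\end{proof}

It remains to check that an outsider cannot afford to pass the test.

\begin{lemma}[The outsider is caught] \label{lem: caught}
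In the game above, $\Out \le 1-c_0\min(1,k\delta)$ for an absolute constant $c_0>0$.
\end{lemma}

\begin{proof}
Fix $\pi \in \Pi$. Let $p_j(r,r')$ be the conditional probability that a point from the cell $(j,r')$ is marked and its column satisfies $v(r)=1$. Call a point from the cell $(j,r)$ {\em exposed} if it is blank, or if its row $u$ satisfies
\begin{equation} \label{eq: exposed}
\frac1\ell \sum_{r'=1}^\ell \big| u(r')-p_j(r,r') \big| \ge \frac18.
\end{equation}
Two words that both violate \eqref{eq: exposed} are at distance less than $\ell/4$. So each cell has a word $u^* \in \CC$ such that all its unexposed points have the row $u^*$. With probability $1/2$, a point has $s(u^*)=-1$, and then it is either exposed or costs $1$. As the budget is $1/2-\delta$, a point is exposed with probability at least $\delta$.

Thus one of the first $\lfloor k/2 \rfloor$ points is exposed with probability at least $1-e^{-k\delta/3}$. Condition on these points and fix an exposed one. If it is blank, the test rejects. If not, then by \eqref{eq: exposed} each of the other $\lceil k/2 \rceil$ points is blank or violates \eqref{eq: consistency} with probability at least $1/(8k)$, independently. Altogether, the test rejects with probability at least $(1-e^{-k\delta/3})(1-e^{-1/16})$.
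\end{proof}

\subsection{Can a different defense help?}
Theorem~\ref{thm: lower} limits only the defense by subsampling. For larger $q$, the insider can produce a fake that no method detects.

Play the same game with $\delta=1/(8k)$, and consider two hypotheses. Under the {\em null} hypothesis, the points are drawn from $\mu$ and corrupted by the adversary. Under the {\em alternative}, they are drawn independently from an unknown distribution supported on points marked according to one table. The only trick available for a point that is already marked is to leave it alone, so the alternative cannot be corrupted.

\begin{theorem}[An undetectable fake] \label{thm: fake}
Let $q \ge k^C$.
\begin{enumerate}
\item There is a test with $O(k)$ samples that identifies the true hypothesis with probability at least $0.99$ against every outsider.
\item Let $n \le k^3\ell^2/4$. An insider can corrupt a null sample of size $n$ so that its law is within $0.1$, in total variation, of a mixture of laws of alternative samples. Consequently, every test with $n$ samples errs with probability at least $0.45$ in some case.
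\end{enumerate}
\end{theorem}

\begin{proof}
(1) Repeat the test of Lemma~\ref{lem: caught} a constant number of times on fresh points, and choose the alternative if all repetitions accept.

(2) Put $\tau = \min\big(1,\frac{\ell}{4}\sqrt{k/n}\big)$, so that $\tau \ge 4\delta$. Define a {\em planted model} as follows. Choose a table $\theta$ uniformly at random. Then draw $n$ independent points whose density with respect to $\mu$ is $1+\tau s(\theta_{jr})$. Marking these points according to $\theta$ gives a mixture of alternative samples.

Let $P$ be the law of the unmarked points in the planted model. Let $\theta'$ be an independent copy of $\theta$, and let $J$ be the number of cells where the two tables agree. The signs $s(u)$ are independent for different words $u$, so
\begin{align*}
1+\chi^2(P \,\|\, \mu^{\otimes n})
&= \E \Big( 1+\frac{\tau^2 J}{k\ell} \Big)^n
\le \E e^{\ell J/16} \\
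&\le \Big( 1+\frac{e^{\ell/16}}{|\CC|} \Big)^{k\ell}
\le \exp\big( k\ell e^{-\ell/16} \big).
\end{align*}
For $C$ large enough, it follows that $P$ and $\mu^{\otimes n}$ are within $0.05$ in total variation.

In the planted model, the marks have independent costs with mean $(1-\tau)/2$, and the budget is at least $(1-\tau)/2+\tau/4$. If $\tau=1$, all costs vanish. Otherwise, Hoeffding's inequality shows that the budget is exceeded with probability at most $e^{-n\tau^2/8} = e^{-k\ell^2/128} \le 0.05$.

Given a null sample $X$, the insider draws $\theta$ from its conditional distribution given $X$ in the planted model. (On samples of planted probability zero, any table will do.) The insider marks $X$ according to $\theta$ if the budget allows, and leaves all points blank otherwise. The law of $(X,\theta)$ is within $0.05$ of its planted law, and the budget accounts for another $0.05$.
\end{proof}

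By Corollary~\ref{cor: upgrade}, $O(k^3\log^2 q \cdot \log^2 k)$ samples suffice to solve this problem against insiders. So the worst-case price of defending against insiders is $k^3\log^2 q$ samples up to the factor $\log^2 k$, whatever defense is used.

\subsection{How to use the data? A hidden table strategy} \label{s: table}
In both theorems the insider follows the same plan.

\smallskip
\begin{quote}
{\bf Hidden table strategy.} {\em After seeing the sample, choose a table whose marks happen to be cheap for this sample. Mark the points according to that table.}
\end{quote}
\smallskip

This explains the exponents. A table holds about $k\ell^2$ bits, so fitting it to the sample saves about $\ell\sqrt{k/n}$ per point. It is also small enough for $k$ points, each carrying $O(\ell)$ bits, to cross-check one another. An outsider has to find the same saving by cheating, and the test has $k$ chances to notice.

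\section{Is the logarithm necessary?}

\subsection{What is not settled}
For fixed $k$ and $q$, our upper and lower bounds match up to a constant. When these parameters grow, the two sides of \eqref{eq: general} differ by a logarithmic factor, which we have not been able to remove. It enters only through the entropy integral in Lemma~\ref{lem: width}.

\subsection{A conjecture}
We expect the lower bound to be the truth:
$$
\Gamma(n,k,q) \lesssim \frac{k^{3/2}\log q}{\sqrt n}.
$$
This would follow from the estimate $W \lesssim \sqrt{HL/n}$ in Lemma~\ref{lem: width}. Note also that the game behind Theorem~\ref{thm: lower} uses the budget. We do not determine the best dependence on $k$ when all tricks are free, as they are in Theorem~\ref{thm: csp}.

\end{document}
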